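\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\bits}{\{0,1\}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\LWE}{\mathrm{LWE}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dec}{\mathrm{dec}}

\title{Nearly Tight Hardness Results for Learning Constant-Depth Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The algorithm of Linial, Mansour and Nisan learns circuits of depth $d$ and size $s$ on $n$ variables from uniformly random examples in time $n^{O(\log^{d-1}s)}$. Kharitonov showed in 1993 that, under a cryptographic assumption, quasi-polynomial time is necessary for large $d$. The correct power of the logarithm has remained open.

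We determine it for every $d\ge 2$. Assuming that Learning with Errors (LWE) with polynomial modulus takes exponential time, every learner needs time $n^{\Omega(\log^{d-1}s/(\log\log s)^d)}$. This holds for noiseless labels, arbitrary hypotheses and error $0.49$. The case $d=2$ shows that the classical $n^{O(\log s)}$ bounds for DNF formulas and decision trees are nearly optimal under the uniform distribution. For every $d$ and polynomial size, our bound exceeds the running time of known learners that use membership queries, so it could not have been obtained from a pseudorandom function.

The main tool is an exact way of removing the noise from LWE. It turns three noisy linear equations modulo a polynomially large prime into one uniformly random example, labelled without error by a fixed function of three linear forms. The proof combines a quadratic change of variables, which makes the noise one-sided, with a fractional tiling lemma for intervals.
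\end{abstract}

\section{Introduction}

We study how much time is needed to learn constant-depth circuits from uniformly random examples. A circuit in this class consists of AND and OR gates of unbounded fan-in, applied to the variables and their negations. Its size is the number of gates. Depth two gives DNF and CNF formulas, and every decision tree can be written in both of these forms. The learning problem is the following.

\begin{definition}\label{def:learn}
Let $\mathcal C$ be a class of functions $\bits^n\to\bits$. An algorithm \emph{learns $\mathcal C$ in time $T$ up to error $\varepsilon$} if the following holds for every $f\in\mathcal C$. Given independent examples $(x,f(x))$ with $x$ uniform in $\bits^n$, it runs for at most $T$ steps and, with probability at least $2/3$, outputs a Boolean circuit $h$ with $\Prb_x(h(x)\ne f(x))\le\varepsilon$.
\end{definition}

The hypothesis $h$ may have any depth, so the learner is improper. The labels carry no noise.

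Linial, Mansour and Nisan~\cite{LMN93} showed that constant-depth circuits can be learned by estimating their low-degree Fourier coefficients. With the sharp Fourier concentration bounds of Boppana~\cite{Bop97} and Tal~\cite{Tal17}, their algorithm learns circuits of depth $d$ and size $s$ up to any constant error in time
\begin{equation}\label{eq:upper}
n^{O(\log^{d-1}s)}.
\end{equation}
For DNF formulas and decision trees, the bound $n^{O(\log s)}$ goes back to Verbeurgt~\cite{Ver90} and to Ehrenfeucht and Haussler~\cite{EH89}. We ask whether the power $d-1$ in~\eqref{eq:upper} can be lowered, for any $d$, by any algorithm.

\paragraph{Previous hardness results}
For statistical query algorithms it cannot. Circuits of depth $d$ and size $s$ compute parities of $\Omega(\log^{d-1}s)$ variables, and parities are hard in that model~\cite{BFJ94}. This says little about general algorithms, since Gaussian elimination learns parities in polynomial time.

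Kharitonov~\cite{Kha93} proved a lower bound against all algorithms, assuming subexponential hardness of factoring. For polynomial size and sufficiently large $d$, it has the form $\exp(\log^{\alpha d}n)$, where $\alpha$ is a small constant that depends on the assumption. In comparison, \eqref{eq:upper} is $\exp(O(\log^d n))$. Arunachalam, Grilo and Sundaram~\cite{AGS21} proved a quasi-polynomial bound from Ring-LWE, which also applies to quantum learners. It too leaves the power of the logarithm undetermined.

For small depths, superpolynomial hardness under the uniform distribution has been derived from other assumptions. At depth two, Blum, Furst, Kearns and Lipton~\cite{BFKL93} proposed a concrete family of functions that is conjectured to be hard. At depth three, hardness follows from assumptions on local pseudorandom generators~\cite{AR16,DV21}. More is known when the example distribution may be chosen adversarially~\cite{ABW10,DSS16}. In that setting, Vardi~\cite{Var26} recently showed that exponential hardness of LWE rules out learning decision trees with $n$ leaves in time $n^{o(\log n/(\log\log n)^2)}$.

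\paragraph{Hardness assumption and main results}
We use the decision version of LWE with Gaussian noise, introduced by Regev~\cite{Reg09}. For a dimension $\ell$, let $p=p_\ell$ be the smallest prime that is at least $\ell^{109}$. The problem $\LWE_\ell$ is to distinguish independent samples
\[
(a,\ \ip{a,r}+\xi \bmod p)\in\Z_p^\ell\times\R/p\Z
\]
from uniformly random pairs. Here the secret $r\in\Z_p^\ell$ is uniform and shared by all samples, $a$ is uniform, and $\xi\sim N(0,\ell^2)$.

\begin{assumption}\label{ass:lwe}
There is a constant $c_0>0$ such that, for all sufficiently large $\ell$, no Boolean circuit of size at most $2^{c_0\ell}$ solves $\LWE_\ell$ with advantage at least $2^{-c_0\ell}$.
\end{assumption}

This is exponential hardness of LWE, in non-uniform form, for one fixed polynomial modulus. For this noise level and any polynomial modulus, the best known classical algorithms take time $2^{\Omega(\ell)}$. By Regev's quantum reduction, the problem is at least as hard as approximating worst-case lattice problems within polynomial factors. We made no effort to lower the exponent $109$. Our main result is the following.

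\begin{theorem}[See Theorem~\ref{thm:full} for the full version]\label{thm:main}
Suppose Assumption~\ref{ass:lwe} holds. For every $d\ge2$ there is a constant $c_d>0$ such that the following holds for all sufficiently large $n$ and all $s$ with $n\le s\le 2^{n^{1/(1000d)}}$. No algorithm learns circuits of depth $d$ and size $s$ on $n$ variables up to error $0.49$ in time
\[
n^{\,c_d\log^{d-1}s/(\log\log s)^d}.
\]
For $d=2$, this holds already for decision trees with at most $s$ leaves.
\end{theorem}

Thus the exponent in~\eqref{eq:upper} is optimal up to a factor $O((\log\log s)^d)$. For polynomial size, learning takes time $n^{\widetilde\Theta(\log n)}$ for decision trees and DNF formulas, $n^{\widetilde\Theta(\log^2n)}$ at depth three, and $n^{\widetilde\Theta(\log^{d-1}n)}$ in general. Here $\widetilde\Theta$ hides powers of $\log\log n$.

The reduction also applies under weaker assumptions. Suppose Assumption~\ref{ass:lwe} holds only with $\ell^\beta$ in place of $c_0\ell$, for some constant $\beta\in(1/d,1)$. Then learning circuits of depth $d$ and size $n$ takes time $\exp(\Omega((\log n/\log\log n)^{\beta d}))$, which is still superpolynomial.

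The hard functions are built from a single predicate on $\Z_p^3$. Representing residues by $0,\dots,p-1$, let
\begin{equation}\label{eq:P}
P(y_1,y_2,y_3)=\begin{cases}0&\text{if }(y_1y_2+y_3\bmod p)<p/2,\\ 1&\text{otherwise.}\end{cases}
\end{equation}
Our second result is unconditional, and it is the main new ingredient.

\begin{theorem}[Informal, see Theorem~\ref{thm:denoise}]\label{thm:denoise-intro}
Let $p$ be a prime that is at least a fixed polynomial in the width of the noise. Three random noisy linear equations in a secret $z\in\Z_p^N$ can be converted into one pair $(U,P(Uz))$, where $U\in\Z_p^{3\times N}$ is exactly uniform and the label is always correct.
\end{theorem}

The conversion never fails, so the modulus does not have to grow with the number of examples.

\paragraph{Future work}
We do not know whether the factor $(\log\log s)^d$ can be removed. Our proof also does not give a tight bound for Boolean juntas under the uniform distribution. The hard functions depend on few coordinates over the alphabet $\Z_p$, but we spend many bits on encoding each coordinate. A version of Theorem~\ref{thm:denoise-intro} for moduli that are powers of two would avoid this.

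\subsection{More on Related Work}

\emph{Membership queries.} The lower bounds of~\cite{Kha93,AGS21} hold even when the learner may query the target, and no bound of that kind can match~\eqref{eq:upper}. Indeed, Tal~\cite{Tal17} showed that circuits of depth $d$ and size $n$ are approximated by polynomials with $\exp(O(\log^{d-1}n\cdot\log\log n))$ monomials. With queries, the algorithm of Kushilevitz and Mansour~\cite{KM93} therefore learns them in this time. Theorem~\ref{thm:main} gives the lower bound $\exp(\Omega((\log n/\log\log n)^d))$ for random examples. Under Assumption~\ref{ass:lwe}, it thus separates the two models at every depth.

\emph{Rounding.} The standard way to derandomize LWE is to round the inner product, as proposed by Banerjee, Peikert and Rosen~\cite{BPR12}. The reductions in~\cite{BPR12,AKPW13,BGMRR16} need a modulus larger than the number of samples, and Newton and Richelson~\cite{NR23} proved a barrier for a natural class of reductions with polynomial modulus. Other deterministic constructions do allow a polynomial modulus and any polynomial number of samples. These include the lattice rounding of Montgomery~\cite{Mon18}, the chained construction of Ding, Jain and Komargodski~\cite{DJK26}, and the quotient rounding of Qian~\cite{Qia26}. The last of these has uniform inputs and is also applied to noiseless learning. Theorem~\ref{thm:denoise-intro} belongs to this line of work, and it makes no claim about ordinary rounding. What matters for us is that it has no failure probability and uses only three inner products.

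\emph{Trading dimension for simplicity.} We embed an $\ell$-dimensional lattice problem into a much larger space, where the target becomes simple. Trade-offs of this kind were used by Gupte, Vafa and Vaikuntanathan~\cite{GVV22} for Gaussian mixtures, by Tiegel~\cite{Tie24} for intersections of halfspaces, and by Vardi~\cite{Var26} for juntas and decision trees. We use the form in~\cite{GVV22}, namely LWE with a sparse secret.

\section{Technical Overview}\label{sec:overview}

\paragraph{Sparse sums and the size of the modulus}
Split $N=tB$ coordinates into $t$ blocks of size $B\approx\sqrt n$, and let $z\in\bits^N$ select one secret coordinate in each block. Known techniques show that noisy samples $(a,\ip{a,z}+e)$, with $a$ uniform in $\Z_p^N$, are as hard to distinguish from uniform as LWE in dimension
\[
\ell\approx\frac{t\log B}{\log p}.
\]
On the other hand, any function of a sum of $t$ residues can be computed in depth $d$ and size $s$ when $t\approx(\log s/\log p)^{d-1}$. If $p=\poly(\ell)$, then $\log p=O(\log\log s)$, and $2^{\Omega(\ell)}$ is the bound in Theorem~\ref{thm:main}.

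The difficulty is that the learner expects noiseless labels. Suppose we label $a$ by the half of $\Z_p$ that contains $\ip{a,z}$. The reduction knows only $\ip{a,z}+e$, so it mislabels roughly a $|e|/p$ fraction of the examples. To serve a learner that uses $T$ examples we would need $p>T$. Then $\ell\le t\log B/\log T$, and even hardness $T=2^\ell$ would give only $\log T\le\sqrt{t\log B}$. We would lose a square root in the exponent. So we need exact labels with a modulus that is polylogarithmic in $T$.

\paragraph{Choosing the label first}
The reduction does not have to pass on the vector $a$ unchanged. It can multiply $a$ by a scalar. It can also shift the hidden inner product by any known amount, by adding that amount to all coordinates of the first block. In this way it can produce, for any $c$ and any $\lambda\ne0$, a vector $u$ with
\[
\ip{u,z}=c+\lambda e
\]
that is otherwise uniform. If all possible values of $c+\lambda e$ have the same label, then the reduction knows this label without knowing $e$. It would remain to find a distribution over such safe pairs $(c,\lambda)$ for which $c+\lambda e$ is exactly uniform.

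For Gaussian noise and the two halves of $\Z_p$, this plan runs into trouble at the endpoints. A progression contained in an interval of integers can reach an endpoint only with its first or last term, and these terms have negligible probability. We need noise whose extreme value is likely.

\paragraph{Making the noise one-sided}
The square $e^2$ has this property: it is nonnegative, and it equals zero with inverse-polynomial probability. This is why the predicate~\eqref{eq:P} contains a product. From three samples with noise vector $e=(e_1,e_2,e_3)$, the reduction can produce a matrix $U$ such that $y=Uz$ is any invertible affine function of $e$. We choose this function so that
\[
y_1y_2+y_3=c+\lambda W(e),
\]
where $W$ is a fixed quadratic polynomial that vanishes at $0$ and is nonnegative on the support of the noise. The choice leaves two free parameters, which we use to make $y_1$ and $y_2$ uniform.

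\paragraph{Tiling an interval}
We are left with a one-dimensional question. Let $W$ be a bounded nonnegative integer random variable that equals zero with probability $\rho$. Is the uniform distribution on a long interval a mixture of copies $c+\lambda W$ contained in that interval? We show that it is, once the length is polynomial in $1/\rho$ and the range of $W$.

The proof is by duality. If there were no such mixture, some function $g$ would have a negative sum, but a nonnegative average on every copy. Scale it so that its minimum is $-1$. Using the copies with small $|\lambda|$, we bound $\norm{g}_2$ independently of the length of the interval. A copy with large random $|\lambda|$ that starts at the minimizer then puts mass $\rho$ on the value $-1$, and its remaining mass on points where $g$ is tiny on average. This is a contradiction.

\paragraph{Comparison to~\cite{Var26}}
Vardi's hard functions also add up a few entries at secret positions. His examples are tables of partial decryptions of a ciphertext. These tables are linear functions, so they are far from uniform. The labels are exact because valid ciphertexts stay away from the decision boundary. Under the uniform distribution, the table entries are independent and the sum falls next to the boundary as often as anywhere else. Sparse-secret LWE deals with the first point, and Theorem~\ref{thm:denoise-intro} deals with the second. His form of the LWE assumption is milder than ours, with quadratic modulus and constant advantage.

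\section{Preliminaries}

\paragraph{Notation}
Logarithms are to base two. We identify $\Z_p$ with $\{0,\dots,p-1\}$. Constants hidden by asymptotic notation may depend on $d$. The \emph{advantage} of a circuit for two distributions is the absolute difference of its acceptance probabilities. Distinguishers may be randomized, since their coins can be fixed. Distance between distributions means total variation distance.

For a finitely supported $g\colon\Z\to\R$, let $\hat g(\theta)=\sum_x g(x)\exp(-\mathrm i\theta x)$. Parseval's identity states that $\norm g_2^2=\frac1{2\pi}\int_0^{2\pi}|\hat g(\theta)|^2\,d\theta$.

\paragraph{Precision}
As usual for LWE with continuous noise, real numbers are represented with $\poly(\ell)$ bits. Gaussians and fixed finite distributions are sampled to the same precision. All our reductions have size $2^{O(\ell)}$, so this changes probabilities by at most $2^{-\Omega(\ell^2)}$, and we ignore it.

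\paragraph{Sparse-secret LWE}
\begin{definition}\label{def:sparse}
Let $\ell,t,B$ be positive integers, $p=p_\ell$ and $N=tB$. Split $\{1,\dots,N\}$ into $t$ blocks of size $B$. Let $\mathcal Z\subseteq\bits^N$ be the set of vectors with exactly one $1$ in each block. Let $\nu$ be the law of
\[
\lfloor V_1+\dots+V_t+\xi\rfloor,
\]
where the $V_j$ are uniform in $[0,1)$, $\xi\sim N(0,(t+1)^2\ell^2)$, and all of these are independent. The \emph{sparse LWE problem with $m$ samples} is to distinguish the following two cases.
\begin{itemize}
\item \emph{Planted:} draw $z\in\mathcal Z$ uniformly, and output $m$ independent pairs $(a,\ip{a,z}+e\bmod p)$, with $a$ uniform in $\Z_p^N$ and $e\sim\nu$ independent of $a$.
\item \emph{Null:} output $m$ independent uniform elements of $\Z_p^N\times\Z_p$.
\end{itemize}
\end{definition}

\paragraph{Standard tools}
We use Farkas' lemma in the following form. If a vector $u$ is not a nonnegative combination of vectors $v_1,\dots,v_m$, then there is a vector $g$ with $\ip{g,v_i}\ge0$ for all $i$ and $\ip{g,u}<0$. We also use the following case of the leftover hash lemma.

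\begin{fact}[\cite{HILL99}]\label{fact:lhl}
Let $p$ be prime, let $z$ be uniform in a nonempty set $\mathcal Z\subseteq\Z_p^N$, and let $C\in\Z_p^{N\times\ell}$ be uniform and independent of $z$. Then $(C,z^\top C)$ is within distance $\frac12\sqrt{p^\ell/|\mathcal Z|}$ of uniform.
\end{fact}

\section{Hardness Under LWE}\label{sec:hardness}

We prove the following unconditional reduction.

\begin{theorem}\label{thm:full}
Fix $d\ge2$. Let $n$ be sufficiently large and let $n\le s\le2^{n^{1/(1000d)}}$. There is an integer
\[
\ell=\Theta\left(\frac{\log n\cdot\log^{d-1}s}{(\log\log s)^d}\right)
\]
with the following property. Let $n\le T\le2^\ell$, and suppose that circuits of depth $d$ and size $s$ on $n$ variables can be learned in time $T$ up to error $0.49$. Then a circuit of size $T^{O(1)}$ solves $\LWE_\ell$ with advantage $\Omega(1/T)$. For $d=2$, it suffices to have a learner for decision trees with at most $s$ leaves.
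\end{theorem}

To deduce Theorem~\ref{thm:main}, take $T=\lfloor2^{c'\ell}\rfloor$, where the constant $c'>0$ is small in terms of $c_0$. Since $\ell/\log n\to\infty$, we have $T\ge n$ for large $n$, and the resulting circuit contradicts Assumption~\ref{ass:lwe}. The bound under the weaker assumption follows in the same way, with $s=n$ and $T=\lfloor2^{c'\ell^\beta}\rfloor$.

The main ingredient is the formal version of Theorem~\ref{thm:denoise-intro}, which we prove in Section~\ref{sec:denoise}.

\begin{theorem}\label{thm:denoise}
Let $\chi$ be a distribution supported on $L$ consecutive integers, let $p\ge(3L)^{36}$ be prime, and let $w\in\Z_p^N$. There is a randomized map that takes $(A,b)\in\Z_p^{3\times N}\times\Z_p^3$ to $(U,j)\in\Z_p^{3\times N}\times\bits$ and has the following properties.
\begin{enumerate}
\item Let $z\in\Z_p^N$ be any vector with $\ip{w,z}=1$. Suppose $A$ is uniform and $b=Az+e$, where $e\sim\chi^3$ is independent of $A$. Then $U$ is uniform, and $j=P(Uz)$ with probability one.
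\item Suppose $(A,b)$ is uniform. Then $U$ is uniform, $j$ is independent of $U$, and $\Prb(j=0)=\frac12+\frac1{2p}$.
\end{enumerate}
The map draws once from a distribution on $\poly(p)$ points that depends only on $\chi$ and $p$, and then performs $O(N)$ operations in $\Z_p$.
\end{theorem}

We need three further lemmas, all of which adapt known arguments. They are proved in Appendix~\ref{app:missing}. The first is a variant of the hardness of LWE with sparse secrets~\cite{GVV22}.

\begin{lemma}\label{lem:sparse}
Suppose $B^t\ge p^{2\ell}$, and a circuit of size $S$ solves the sparse LWE problem with $m$ samples with advantage $\varepsilon$. Then a circuit of size $S+\poly(m,N,\ell)$ solves $\LWE_\ell$ with advantage at least $(\varepsilon-p^{-\ell/2})/(2m)$.
\end{lemma}

The second encodes residues by bits, which are read only as far as necessary, as in~\cite{KY76}.

\begin{lemma}\label{lem:encode}
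Let $2^R\ge p$. Identify $\bits^R$ with $\{0,\dots,2^R-1\}$, and define $\dec(x)=\lfloor px/2^R\rfloor\in\Z_p$. Then $\dec$ is onto and is computed by a decision tree with at most $pR$ leaves. Moreover, a uniformly random preimage of a uniformly random residue is within distance $p2^{-R}$ of uniform on $\bits^R$.
\end{lemma}

The third is the usual divide-and-conquer circuit for parity, stated for a general group.

\begin{lemma}\label{lem:circuit}
Let $d,\Delta\ge2$ and $k\ge1$ be integers, and let $t=k^{d-1}$. Let $\Gamma$ be an abelian group with $|\Gamma|\le\Delta$. Suppose each of $h_1,\dots,h_t\colon\bits^n\to\Gamma$ is computed by a decision tree with at most $\Delta$ leaves. Then for every $\Phi\colon\Gamma\to\bits$, the function $\Phi(h_1+\dots+h_t)$ has a circuit of depth $d$ and size at most $\Delta^{2(d-1)k}$. For $d=2$, it also has a decision tree with at most $\Delta^k$ leaves.
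\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
Let $\kappa=d\log\log s$, and set
\[
k=\left\lfloor\frac{\log s}{700(d-1)\kappa}\right\rfloor,\qquad
t=k^{d-1},\qquad
B=\lfloor\sqrt n\rfloor,\qquad
\ell=\left\lfloor\frac{t\log B}{220\kappa}\right\rfloor.
\]
Let $p=p_\ell$, $N=tB$ and $R=\ell^2$. Since $s\ge n$, the integer $k$ tends to infinity with $n$. The upper bound on $s$ gives $\kappa\le(\log n)/1000$, so $\log B\ge220\kappa$ and hence $\ell\ge t$. In particular, $\ell$ tends to infinity and has the claimed order.

We also have $\ell\le\log^d s=2^\kappa\le n^{1/1000}$. By Bertrand's postulate, $p\le2\ell^{109}\le\ell^{110}$. Therefore, for large $n$,
\begin{equation}\label{eq:params}
B^t\ge2^{220\kappa\ell}\ge p^{2\ell},\qquad
(pR)^3\le2^{336\kappa},\qquad
3NR\le3\ell^3\sqrt n\le n.
\end{equation}

\paragraph{The target functions are small circuits}
Split the first $3NR$ bits of $x\in\bits^n$ into $3N$ strings of length $R$. Applying $\dec$ to each string gives a matrix $U(x)\in\Z_p^{3\times N}$. For $z\in\mathcal Z$, define
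\[
f_z(x)=P(U(x)z).
\]
The vector $U(x)z$ is the sum of $t$ columns of $U(x)$. By Lemma~\ref{lem:encode}, each column is computed by a decision tree with at most $\Delta=(pR)^3$ leaves. Apply Lemma~\ref{lem:circuit} with $\Gamma=\Z_p^3$ and $\Phi=P$. By~\eqref{eq:params}, the function $f_z$ has a circuit of depth $d$ and size at most
\[
\Delta^{2(d-1)k}\le2^{672(d-1)\kappa k}\le s.
\]
If $d=2$, it also has a decision tree with at most $\Delta^k\le s$ leaves. So the learner's guarantee applies to every $f_z$.

\paragraph{The reduction}
Let $\chi$ be the distribution $\nu$ of Definition~\ref{def:sparse}, conditioned on $|e|<\ell^3/2$. It is supported on $L=\ell^3$ consecutive integers. For large $\ell$ we have $(3L)^{36}=3^{36}\ell^{108}\le p$. Let $w$ be the indicator vector of the first block, so that $\ip{w,z}=1$ for all $z\in\mathcal Z$. We use the map of Theorem~\ref{thm:denoise} for this $\chi$ and $w$.

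We are given $m=3(T+10^6)$ samples of the sparse LWE problem. We group them into triples and map each triple to a pair $(U,j)$. We replace each entry of $U$ by a uniformly random preimage under $\dec$, and append $n-3NR$ uniform bits. This gives an example $(x,j)\in\bits^n\times\bits$.

We run the learner for at most $T$ steps on the first $T$ examples. If it has not output a circuit $h$, we answer ``null''. Otherwise we answer ``planted'' exactly when $h$ errs on at most a $0.495$ fraction of the remaining $10^6$ examples. Since $N,\ell,p\le n\le T$, this procedure is computed by a circuit of size $T^{O(1)}$. The distribution used by Theorem~\ref{thm:denoise} is hard-wired into it.

\paragraph{The planted case}
Fix $z$. Since $t\le\ell$, the Gaussian $\xi$ in Definition~\ref{def:sparse} has standard deviation at most $2\ell^2$. The distance between $\nu$ and $\chi$ is therefore at most
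\[
\Prb(|\xi|\ge\ell^3/4)\le2\exp(-\ell^2/128).
\]
Suppose the noise is drawn from $\chi$. Then, by Theorem~\ref{thm:denoise}, the matrix $U$ is uniform and $j=P(Uz)=f_z(x)$. By Lemma~\ref{lem:encode}, the string $x$ is within distance $3Np2^{-R}$ of uniform. Altogether, the list of examples is within distance
\[
2m\exp(-\ell^2/128)+mNp2^{-\ell^2}=o(1)
\]
of a list of independent uniform examples labelled by $f_z$. Here we used $N,p\le T\le2^\ell$.

On such a list, $h$ has error at most $0.49$ with probability at least $2/3$. In that event, Hoeffding's inequality shows that its empirical error exceeds $0.495$ with probability at most $\exp(-50)$. For large $n$, we thus answer ``planted'' with probability at least $0.6$.

\paragraph{The null case}
Now each label is independent of its string $x$, and takes each value with probability at least $\frac12-\frac1{2p}\ge0.499$. So every hypothesis has error at least $0.499$. The test examples are independent of $h$. By Hoeffding's inequality, we answer ``planted'' with probability at most $\exp(-32)$.

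We have solved the sparse LWE problem with advantage at least $1/2$. By~\eqref{eq:params} and Lemma~\ref{lem:sparse}, a circuit of size $T^{O(1)}$ solves $\LWE_\ell$ with advantage $\Omega(1/m)=\Omega(1/T)$.
\end{proof}

\section{Exact Noise Removal}\label{sec:denoise}

In this section we prove Theorem~\ref{thm:denoise}. We begin with the tiling lemma.

\begin{lemma}\label{lem:tile}
Let $D\ge1$ be an integer, and let $W$ be a random variable with values in $\{0,\dots,D\}$ and $\Prb(W=0)\ge\rho>0$. Let $J$ be a set of $K\ge5000D^3/\rho^6$ consecutive integers. Call $(c,\lambda)\in\Z^2$ \emph{admissible} if $\lambda\ne0$ and both $c$ and $c+\lambda D$ lie in $J$. Then there is a random admissible pair $(c,\lambda)$, independent of $W$, such that $c+\lambda W$ is uniform on $J$.
\end{lemma}

\begin{proof}
We may assume $J=\{0,\dots,K-1\}$. There are finitely many admissible pairs, and for each of them the law of $c+\lambda W$ is a probability vector in $\R^J$. It suffices to write the uniform distribution as a nonnegative combination of these vectors, because the coefficients then sum to one.

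Suppose this is impossible. By Farkas' lemma there is $g\colon J\to\R$ with
\begin{equation}\label{eq:dual}
\sum_{x\in J}g(x)<0
\qquad\text{and}\qquad
\E\,g(c+\lambda W)\ge0\quad\text{for all admissible }(c,\lambda).
\end{equation}
Scale $g$ so that its minimum is $-1$, and extend it by zero to all of $\Z$.

\paragraph{Short progressions bound the norm of $g$}
Let $\Lambda=\lceil2/\rho\rceil$, so that $2\le\Lambda\le3/\rho$. Let $\mu$ be the law of the difference of two independent uniform elements of $\{1,\dots,\Lambda\}$. Then $\mu$ is symmetric and supported in $(-\Lambda,\Lambda)$, and $\mu(0)=1/\Lambda$. Its Fourier transform is a squared modulus, so $\hat\mu\ge0$, and $\hat\mu(0)=1$. For $c\in\Z$, define
\[
F(c)=\sum_{\lambda\ne0}\mu(\lambda)\,\E\,g(c+\lambda W).
\]

Since $g\ge-1$, we have $F\ge-1$ everywhere. Consider the window $\{c-\Lambda D,\dots,c+\Lambda D\}$. If it is contained in $J$, then all pairs in the sum are admissible, so $F(c)\ge0$. If it is disjoint from $J$, then $F(c)=0$. In the remaining case it contains $\{-1,0\}$ or $\{K-1,K\}$, which happens for at most $4\Lambda D$ values of $c$. Hence the negative part of $F$ has total mass at most $4\Lambda D$. The positive part has smaller mass, because
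\[
\sum_cF(c)=\Bigl(1-\frac1\Lambda\Bigr)\sum_xg(x)<0.
\]
It follows that $\norm F_2\le\norm F_1\le8\Lambda D\le24D/\rho$.

On the Fourier side,
\[
\hat F(\theta)=\hat g(\theta)\Bigl(\E\,\hat\mu(\theta W)-\frac1\Lambda\Bigr).
\]
The event $W=0$ contributes at least $\rho$ to the expectation, and all other contributions are nonnegative. So the factor in parentheses is at least $\rho/2$ for every $\theta$. By Parseval's identity,
\begin{equation}\label{eq:l2}
\norm g_2\le\frac2\rho\norm F_2\le\frac{48D}{\rho^2}.
\end{equation}

\paragraph{Long progressions give a contradiction}
Choose $x\in J$ with $g(x)=-1$, and let $q=\lfloor(K-1)/(2D)\rfloor$. One endpoint of $J$ is at distance at least $(K-1)/2$ from $x$. So there is a sign $\tau\in\{\pm1\}$ such that $(x,\tau\lambda)$ is admissible for all $\lambda\in\{1,\dots,q\}$.

For each fixed integer $v\ge1$, the $q$ points $x+\tau\lambda v$ are distinct. By Cauchy--Schwarz, the average of $g$ over them is at most $\norm g_2/\sqrt q$. We average~\eqref{eq:dual} over $\lambda$ and separate the event $W=0$:
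\[
0\le\frac1q\sum_{\lambda=1}^q\E\,g(x+\tau\lambda W)\le-\rho+\frac{\norm g_2}{\sqrt q}.
\]
Together with~\eqref{eq:l2}, this gives $q\le2304D^2/\rho^6$. But the assumption on $K$ gives $q\ge2500D^2/\rho^6-2$, which is larger.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:denoise}]
We first subtract a most likely value of $\chi$ from each entry of $b$. This keeps uniform inputs uniform. So we may assume that $\chi$ is supported in $[-L,L]$ and that $\chi(0)\ge1/L$.

\paragraph{One-sided noise}
For $e\in\Z^3$, define
\[
\psi(e)=e_1+4Le_2+16L^2e_3,\qquad
\psi'(e)=\psi(e)+e_2,\qquad
W(e)=\psi(e)\psi'(e)+e_3.
\]
We claim that $0\le W(e)\le500L^6$ whenever all $|e_i|\le L$. If $e_2=e_3=0$, then $W(e)=e_1^2\ge0$. If $e_3=0$ and $e_2\ne0$, then $|\psi(e)|\ge4L-L=3L$. If $e_3\ne0$, then $|\psi(e)|\ge16L^2-4L^2-L\ge3L$. In the last two cases,
\[
W(e)\ge|\psi(e)|\,(|\psi(e)|-L)-L\ge6L^2-L>0.
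\]
For the upper bound, $|\psi(e)|\le21L^3$ and $|\psi'(e)|\le22L^3$, so $W(e)\le463L^6$. This proves the claim.

Since $W(0)=0$, the random variable $W(e)$ with $e\sim\chi^3$ satisfies the hypothesis of Lemma~\ref{lem:tile} with $D=500L^6$ and $\rho=L^{-3}$. Let
\[
J_0=\{0,\dots,(p-1)/2\},\qquad J_1=\{(p+1)/2,\dots,p-1\}.
\]
We have $5000D^3/\rho^6<10^{12}L^{36}$ and $p\ge(3L)^{36}>10^{17}L^{36}$. So the lemma applies to both intervals.

\paragraph{The map}
Draw the following coins, independently of the input. First choose $j\in\bits$ with probability $|J_j|/p$. Then draw $(c,\lambda)$ from the distribution that Lemma~\ref{lem:tile} gives for $J_j$. Finally, draw $\alpha,\beta\in\Z_p$ uniformly and independently. Define an affine map $Y\colon\Z_p^3\to\Z_p^3$ by
\begin{align*}
Y_1(e)&=\alpha+\psi(e),\\
Y_2(e)&=\beta+\lambda\psi'(e),\\
Y_3(e)&=c-\alpha\beta-\beta\psi(e)-\alpha\lambda\psi'(e)+\lambda e_3.
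\end{align*}
Expanding the product gives
\begin{equation}\label{eq:identity}
Y_1(e)Y_2(e)+Y_3(e)=c+\lambda W(e)\pmod p.
\end{equation}
Write $Y(e)=Y(0)+He$ with $H\in\Z_p^{3\times3}$. The map outputs the label $j$ and the matrix
\[
U=(Y(0)+Hb)\,w^\top-HA.
\]
This has the stated cost.

We note that $H$ is invertible. Admissibility gives $0<|\lambda|<p$, so $\lambda$ is invertible modulo $p$. Suppose $He=0$. The first two coordinates give $\psi(e)=\psi'(e)=0$, and hence $e_2=0$. The third coordinate then gives $e_3=0$, and finally $e_1=\psi(e)=0$.

\paragraph{Noisy equations give correct labels}
Suppose $b=Az+e$ and $w^\top z=1$. Then
\begin{equation}\label{eq:U}
U=Y(e)\,w^\top-HA(I-zw^\top),
\end{equation}
and therefore $Uz=Y(e)$. Since $0\le W(e)\le D$, the integer $c+\lambda W(e)$ lies between $c$ and $c+\lambda D$, so it belongs to $J_j$. By~\eqref{eq:identity}, $P(Uz)=j$.

\paragraph{The examples are uniform}
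We first show that $Y(e)$ is uniform on $\Z_p^3$, over the choice of $e$ and the coins. Given $j$, the integer $c+\lambda W(e)$ is uniform on $J_j$. By the choice of $j$, it is therefore uniform on $\Z_p$. Given $(j,c,\lambda,e)$, the pair $(Y_1(e),Y_2(e))$ is uniform, because $\alpha$ and $\beta$ are. So by~\eqref{eq:identity}, the image of $Y(e)$ under the bijection $y\mapsto(y_1,y_2,y_1y_2+y_3)$ is uniform. Hence $Y(e)$ is uniform.

Now condition on $e$ and on all the coins, so that only $A$ is random. Let $\mathcal K=\{V\in\Z_p^{3\times N}:Vz=0\}$. The linear map $A\mapsto A(I-zw^\top)$ takes values in $\mathcal K$ and is the identity on $\mathcal K$. It thus sends a uniform matrix to a uniform element of $\mathcal K$. Left multiplication by $-H$ permutes $\mathcal K$. By~\eqref{eq:U}, the matrix $U$ is conditionally uniform on the coset $\{V:Vz=Y(e)\}$. These $p^3$ cosets have equal size and partition $\Z_p^{3\times N}$, and $Y(e)$ is uniform. So $U$ is uniform, which proves the first property.

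\paragraph{Uniform inputs give independent labels}
Suppose $(A,b)$ is uniform, and condition on $b$ and on all the coins. Since $H$ is invertible, $HA$ is uniform, and so is $U$. Hence $U$ is uniform and independent of $j$. Finally, $\Prb(j=0)=|J_0|/p=\frac12+\frac1{2p}$.
\end{proof}

\appendix

\section{Deferred Lemmas}\label{app:missing}

\subsection{Hardness of Sparse-Secret LWE}

The proof follows the lossy-matrix argument of Goldwasser, Kalai, Peikert and Vaikuntanathan~\cite{GKPV10}, which was refined for binary and sparse secrets in~\cite{BLPRS13,Mic18,GVV22}. To keep the modulus polynomial, we complete the covariance of the noise to a multiple of the identity, as in~\cite{KY16}.

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
Write $\mathbb T=\R/p\Z$ and $\sigma=\ell$. For $z\in\mathcal Z$, let $M_z$ be the $(N+1)\times N$ integer matrix obtained by appending the row $z^\top$ to the identity. The largest eigenvalue of $M_z^\top M_z=I+zz^\top$ is $t+1$. Hence
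\[
\Sigma_z=(t+1)\sigma^2I-\sigma^2M_zM_z^\top
\]
is positive semidefinite.

We define four distributions on lists of $m$ vectors in $\mathbb T^{N+1}$. The vector $z\in\mathcal Z$ and the matrices $C\in\Z_p^{N\times\ell}$ and $C'\in\Z_p^{(N+1)\times\ell}$ are uniform and drawn once. Everything indexed by $i\in\{1,\dots,m\}$ is drawn afresh for each $i$. In particular, $r_i\in\Z_p^\ell$ is uniform and $\zeta_i\sim N(0,\Sigma_z)$. The $i$-th vector is as follows.
\begin{itemize}
\item In $\mathcal H_0$, it is $M_zy_i+\zeta_i$, with $y_i$ uniform in $\mathbb T^N$.
\item In $\mathcal H_1$, it is $M_zy_i+\zeta_i$, with $y_i=Cr_i+\xi_i$ and $\xi_i\sim N(0,\sigma^2I)$.
\item In $\mathcal H_2$, it is $C'r_i+\xi_i'$, with $\xi_i'\sim N(0,(t+1)\sigma^2I)$.
\item In $\mathcal H_3$, it is uniform.
\end{itemize}
We round all coordinates down to $\Z_p$ before passing them to the given circuit.

\paragraph{The two ends}
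Rounding turns $\mathcal H_3$ into the null distribution. We claim that it turns $\mathcal H_0$ into the planted distribution. Fix $z$, and write the $i$-th vector as $(x,x')\in\mathbb T^N\times\mathbb T$. Then $x$ is uniform and independent of $\zeta_i$. The vector $v=(-z,1)$ satisfies $v^\top M_z=0$, so
\[
x'=\ip{x,z}+\ip{v,\zeta_i}\bmod p.
\]
The Gaussian $\ip{v,\zeta_i}$ has variance $v^\top\Sigma_zv=(t+1)^2\sigma^2$. The vector $a=\lfloor x\rfloor$ is uniform in $\Z_p^N$ and independent of the fractional parts of $x$, which are independent and uniform in $[0,1)$. Exactly $t$ of these fractional parts occur in $\ip{x,z}$. Thus $\lfloor x'\rfloor=\ip{a,z}+e\bmod p$, with $e\sim\nu$ independent of $a$.

\paragraph{The three steps}
Let $\eta$ be the best advantage for $\LWE_\ell$ among circuits of size $S+\poly(m,N,\ell)$, for a sufficiently large fixed polynomial.

We pass from $\mathcal H_0$ to $\mathcal H_1$ by changing one $y_i$ at a time. Given $N$ samples $(C,y)$ of $\LWE_\ell$, a circuit can use $y$ as $y_i$ and generate everything else itself. So each change alters the acceptance probability by at most $\eta$, and all of them together by at most $m\eta$.

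In $\mathcal H_1$, the $i$-th vector is $M_zCr_i+(M_z\xi_i+\zeta_i)$. For every $z$, the term in parentheses has law $N(0,(t+1)\sigma^2I)$. Thus $\mathcal H_1$ is $\mathcal H_2$ with $C'$ replaced by $M_zC$, which is $C$ with the row $z^\top C$ appended. Since $|\mathcal Z|=B^t\ge p^{2\ell}$, Fact~\ref{fact:lhl} shows that $\mathcal H_1$ and $\mathcal H_2$ are within distance $p^{-\ell/2}$.

We pass from $\mathcal H_2$ to $\mathcal H_3$ one vector at a time as well. Given $N+1$ samples $(C',y)$ of $\LWE_\ell$, a circuit uses $y$ plus independent $N(0,t\sigma^2I)$ noise as the $i$-th vector. These changes cost at most $m\eta$ in total.

Adding up the three steps gives $\varepsilon\le2m\eta+p^{-\ell/2}$, as claimed.
\end{proof}

\subsection{Decision Trees and Circuits}

\begin{proof}[Proof of Lemma~\ref{lem:encode}]
Every residue has $\lfloor2^R/p\rfloor$ or $\lceil2^R/p\rceil$ preimages. So $\dec$ is onto, and the image of a uniform string is within distance $p2^{-R}$ of uniform on $\Z_p$. Choosing a random preimage maps this image distribution back to the uniform distribution on strings, and it cannot increase distances. This proves the last claim.

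For the decision tree, read $x$ from the most significant bit, and stop as soon as $\dec(x)$ is determined. The function $\dec$ is nondecreasing and changes its value $p-1$ times. The internal nodes at a given depth correspond to disjoint intervals, on each of which $\dec$ is not constant. Hence there are at most $p-1$ of them. The tree has at most $(p-1)R$ internal nodes, and so at most $(p-1)R+1\le pR$ leaves.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:circuit}]
We show by induction on $d$ that there is a circuit of the stated size whose output gate is an OR. Applying this to $1-\Phi$ and using De Morgan's laws then also gives one whose output gate is an AND.

For $d=2$, run the $k$ trees one after another. This gives a decision tree with at most $\Delta^k$ leaves. Its accepting leaves form a DNF formula with at most $\Delta^k+1\le\Delta^{2k}$ gates.

For $d>2$, split the functions into $k$ groups of $k^{d-2}$ each, and let $G_1,\dots,G_k$ be the sums of the groups. Then
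\[
\Phi(h_1+\dots+h_t)=\bigvee_{\substack{\gamma_1,\dots,\gamma_k\in\Gamma\\ \Phi(\gamma_1+\dots+\gamma_k)=1}}\ \bigwedge_{i=1}^k\,[G_i=\gamma_i].
\]
By induction, each indicator $[G_i=\gamma_i]$ has a circuit of depth $d-1$ and size at most $S'=\Delta^{2(d-2)k}$ whose output gate is an AND. We merge the $k$ output gates in each conjunction. The resulting circuit has depth $d$, and its size is at most
\[
1+\Delta^k\,kS'\le(k+1)\Delta^kS'\le\Delta^{2k}S'=\Delta^{2(d-1)k}.\qedhere
\]
\end{proof}

\end{document}
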